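\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\str}{str}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Bi-Lipschitz homogeneous planes]{Bi-Lipschitz homogeneous planes without bi-Lipschitz parameterizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq2$ and $L>1$ we construct two $L$-bi-Lipschitz homogeneous, Ahlfors $n$-regular, geodesic quasisymmetric images of $\R^n$. The first contains no bi-Lipschitz copy of an $n$-ball. The second is a smooth Riemannian manifold that has no quasi-isometric embedding into Hilbert space. This answers questions of Freeman and Le Donne in the negative. We also obtain a roughly transitive graph that is not quasi-isometric to any homogeneous metric space, answering a question of Benjamini.
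\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Every bi-Lipschitz image of $\R^2$ is Ahlfors $2$-regular, linearly locally connected, and uniformly bi-Lipschitz homogeneous. The first two properties do not characterize such images among metric planes, as was shown by Laakso \cite{Laakso} and Bishop \cite{Bishop}. Freeman \cite{Freeman} proved that the three together do, provided that the maps giving homogeneity form a group, and he asked whether this proviso can be dropped. We show that it cannot, even when the bi-Lipschitz constant of the maps is arbitrarily close to $1$.

The failure occurs in every dimension $n\geq2$, at small scales as well as at large scales. Our examples are conformal deformations of $\R^n$, made one scale at a time. The main point is that a map with small distortion can be approximated, at almost no cost, by a map whose local forms come from a fixed finite list. A set of small measure still has small measure after we add its images under all words of bounded length in this list. This lets us insert an obstruction to flatness that is almost invariant under every approximating map.

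The results are stated in Section~\ref{S:main}, and Section~\ref{S:prelims} fixes notation. Section~\ref{S:invariant} contains the approximation argument. The two obstructions are described in Sections~\ref{S:carpets} and~\ref{S:diamonds}. We prove the theorems in Section~\ref{S:towers} and the corollaries in Section~\ref{S:remains}.

\section{Main Results}\label{S:main}

A metric space is \emph{$L$-bi-Lipschitz homogeneous} if any point can be sent to any other by an $L$-bi-Lipschitz self-homeomorphism. Our starting point is \cite[Theorem 2.1]{Freeman}.

\begin{fact}\label{F:Freeman}
Let $X$ be a proper, Ahlfors $2$-regular, linearly locally connected metric space homeomorphic to $\R^2$. Then $X$ is bi-Lipschitz equivalent to $\R^2$ if and only if some group of uniformly bi-Lipschitz maps acts transitively on $X$.
\end{fact}

Question 2.8 of \cite{Freeman} asks whether $L$-bi-Lipschitz homogeneity suffices here. Le Donne \cite{LD-doubling,LD-smooth} had asked the local question: is every bi-Lipschitz homogeneous geodesic surface locally bi-Lipschitz equivalent to $\R^2$? Berestovski\u{\i} \cite{Berestovskii} gives a positive answer when the maps are isometries, and Le Donne \cite{LD-smooth} does so when they belong to a Lie group acting on the surface. In general such surfaces are known to be locally doubling and locally linearly contractible \cite{LD-doubling}. Both questions have a negative answer.

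\begin{theorem}\label{T:small}
Let $n\geq2$ and $L>1$. There is a proper geodesic distance $d$ on $\R^n$ such that $X=(\R^n,d)$ has the following properties.
\begin{itemize}
\item[$(a)$] $X$ is Ahlfors $n$-regular, and the identity $\R^n\to X$ is quasisymmetric.
\item[$(b)$] $X$ is $L$-bi-Lipschitz homogeneous.
\item[$(c)$] No nonempty open subset of $\R^n$ has a bi-Lipschitz embedding into $X$.
\end{itemize}
Moreover, $d(x,y)^n\simeq\int_{B(x;|x-y|)}\omega$ for some $A_1$ weight $\omega$.
\end{theorem}

By $(a)$, the space $X$ is linearly locally connected and linearly locally contractible. No open subset of $X$ is bi-Lipschitz equivalent to a sub-Riemannian manifold. Indeed, such a manifold would have equal Hausdorff and topological dimensions, so it would be Riemannian near its regular points \cite{Mitchell}, contrary to $(c)$.

Since $\omega$ is an $A_1$ weight, $X$ has a bi-Lipschitz embedding into some Euclidean space \cite{Semmes-strong}. One might hope that homogeneity always gives such an embedding, or that the failure above is due to a lack of smoothness. The next theorem rules out both possibilities.

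\begin{theorem}\label{T:large}
Let $n\geq2$ and $L>1$. There is a complete smooth Riemannian metric on $\R^n$, with bounded curvature and positive injectivity radius, which satisfies $(a)$ and $(b)$ of Theorem~\ref{T:small} and admits no quasi-isometric embedding into a Hilbert space.
\end{theorem}

Either theorem determines exactly when the group can be omitted from Fact~\ref{F:Freeman}.

\begin{corollary}\label{C:sharp}
For $L\geq1$, the following are equivalent.
\begin{itemize}
\item[$(a)$] Every $L$-bi-Lipschitz homogeneous space satisfying the assumptions of Fact~\ref{F:Freeman} is bi-Lipschitz equivalent to $\R^2$.
\item[$(b)$] $L=1$.
\end{itemize}
\end{corollary}

The group is also needed in Freeman's criterion \cite[Corollary 2.3]{Freeman} for the quasiconformal Jacobian problem \cite{BHS}.

\begin{corollary}\label{C:QC}
For $n\geq2$ there is an $A_1$ weight on $\R^n$ whose associated metric space is uniformly bi-Lipschitz homogeneous, but which is not comparable to the Jacobian of any quasiconformal homeomorphism of $\R^n$.
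\end{corollary}

A graph is \emph{roughly transitive} if any vertex can be sent to any other by a self-quasi-isometry with uniform constants. Benjamini asked whether there is an infinite roughly transitive graph that is not quasi-isometric to a homogeneous space (see \cite{Benjamini,BFT}).

\begin{corollary}\label{C:graph}
There is a connected, roughly transitive graph of bounded degree and quadratic growth that is not quasi-isometric to any metric space with a transitive isometry group.
\end{corollary}

The two obstructions that we use are adapted from earlier work. The idea that a carpet of small area retains short curves under distortion is Bishop's \cite{Bishop}. The use of diamonds to prevent embeddings goes back to Laakso \cite{Laakso} and Lang and Plaut \cite{LP}. In both cases we pass to ever shorter segments of ever larger stretch, as in those two papers and in \cite{BK}. Our contribution is to make these obstructions compatible with homogeneity.

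The construction needs widely separated scales. We therefore make no claim about the inversion invariant setting of \cite[Theorem 2.4]{Freeman} and \cite{FLD}, and we leave the following question open.

\begin{question}
Can a bi-Lipschitz homogeneous geodesic surface have Hausdorff dimension greater than $2$?
\end{question}

\section{Preliminaries}\label{S:prelims}

Fix $n\geq2$ and $L>1$. The letter $C$, and the constants implicit in $O(\cdot)$ and $\simeq$, depend only on $n$. We fix a number $a>0$, sufficiently small in terms of $n$, with $e^{3a}/(1-a)<L$. The letter $\eps$ always denotes a number in $(0,a^2]$. We write $B(x;r)$ for a Euclidean ball, $|A|$ for the Lebesgue measure of a set, $|I|$ for the length of a segment, and $Q_0=[0,1]^n$. A weight $\omega$ is an \emph{$A_1$ weight} if its mean on each ball is at most a fixed multiple of its essential infimum there.

The following is standard; see \cite{DS} and \cite[pp.~342--343]{Semmes-params}.

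\begin{fact}\label{F:DS}
Let $\mu$ be a doubling measure and $d$ a distance on $\R^n$ such that
\begin{equation}\label{E:DS}
d(x,y)^n\simeq\mu(B(x;|x-y|))\qquad\text{for all }x,y\in\R^n.
\end{equation}
Then $(\R^n,d)$ is Ahlfors $n$-regular and the identity $\R^n\to(\R^n,d)$ is quasisymmetric.
\end{fact}

The doubling property already follows from \eqref{E:DS}. Indeed, if $y$ is the midpoint of $[x,z]$, then \eqref{E:DS} gives $d(y,z)\simeq d(y,x)$, and so $d(x,z)\leq Cd(x,y)$.

\medskip
A \emph{density} is a continuous function $\rho$ on $\R^n$ that is bounded above and below by positive constants. We put $\len_\rho(\gamma)=\int_\gamma\rho\,ds$ and denote the resulting geodesic distance by $d_\rho$. We call $\rho$ \emph{$R$-slow} if $1/\rho$ is $(1/R)$-Lipschitz. Equivalently, $\log\rho$ is $(1/R)$-Lipschitz for $d_\rho$. In this case $\rho/r$ is $(R/r)$-slow. Also, if $t\leq R/10$ and $y,z$ lie in $B(x;t/\rho(x))$ or within $d_\rho$-distance $t$ of $x$, then
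\begin{equation}\label{E:slow}
\rho(y)=(1+O(t/R))\rho(x),\qquad d_\rho(y,z)=(1+O(t/R))\rho(x)|y-z|.
\end{equation}

For $0\leq\delta,\zeta\leq1/4$, consider the compact convex set of matrices
\[\cM(\delta,\zeta)=\{t\,\Id+M:\ e^{-\delta}\leq t\leq e^\delta,\ \|M\|\leq\zeta t\}.\]
A \emph{$(\delta,\zeta)$-map for $\rho$} is a locally Lipschitz map $f:\R^n\to\R^n$ such that
\[\frac{\rho(f(x))}{\rho(x)}Df(x)\in\cM(\delta,\zeta)\qquad\text{for almost every }x.\]
Averaging $Df$ along segments gives $f(x)-f(y)=t(\Id+M)(x-y)$, where $\|M\|\leq\zeta$ and $t$ is bounded away from $0$ and $\infty$. Thus $f$ is injective and proper, and hence a homeomorphism. The same averaging in small balls shows that $f$ changes $\rho$-lengths by a factor of at most $e^\delta/(1-\zeta)\leq2$. It is therefore bi-Lipschitz for $d_\rho$ with this constant.

Given points $x_0,y_0$, we say that $f$ is \emph{pinned at scale $R$} (for $\rho$) if
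\[f(x)=y_0+\frac{\rho(x_0)}{\rho(y_0)}(x-x_0)\qquad\text{for }x\in B(x_0;R/\rho(x_0)).\]

\section{Almost Invariant Densities}\label{S:invariant}

Let $S$ be a large integer and $\rho$ an $S^2$-slow density. Write each closed dyadic cube as $Q=h_Q(Q_0)$, where $h_Q(y)=c_Q+\ell_Qy$ and $\ell_Q$ is the side length. Let $\cQ$ be the family of all dyadic cubes with
\[1\leq\ell_Q\,\rho(c_Q)\leq4.\]
By \eqref{E:slow}, these cubes cover $\R^n$, the concentric cubes $3Q$ have bounded overlap, and $\ell_Q\simeq1/\rho$ on $3Q$. Fix a smooth function $\varphi\geq0$ that is supported in $3Q_0$ and equals $1$ on $Q_0$. Dividing the functions $\varphi\circ h_Q^{-1}$ by their sum gives a partition of unity $(\varphi_Q)_{Q\in\cQ}$ with $|\nabla\varphi_Q|\leq C\rho$.

Let $f$ be a $(\delta,\zeta)$-map for $\rho$ with $\delta,\zeta\leq1/8$. For $x\in\R^n$ put $B_x=B(x;S/\rho(x))$, and define an affine map by
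\[\Pi_x(y)=\frac1{|B_x|}\int_{B_x}f+\Big(\frac1{|B_x|}\int_{B_x}Df\Big)(y-x).\]
For $Q\in\cQ$, let $m_Q$ be the power of $2$ with $1\leq m_Q\,\rho(f(c_Q))<2$. Round each coefficient of $m_Q^{-1}\Pi_{c_Q}\circ h_Q$ to a nearest multiple of $1/S$, and write the resulting affine map as $m_Q^{-1}A_Q\circ h_Q$. The \emph{rounding} of $f$ is the smooth map
\[\tilde f=\sum_{Q\in\cQ}\varphi_QA_Q.\]

\begin{lemma}\label{L:round}
The rounding $\tilde f$ is a $(\delta+C/S,\zeta+C/S)$-map for $\rho$. For every $x$, with $\lambda=\rho(x)/\rho(f(x))$, we have $|\tilde f(x)-f(x)|\leq CS/\rho(f(x))$ and
\begin{equation}\label{E:round}
|\tilde f(x)-\Pi_x(x)|\leq\frac{C\lambda}{S\rho(x)},\qquad\|D\tilde f(x)-D\Pi_x\|\leq\frac{C\lambda}S.
\end{equation}
\end{lemma}

\begin{proof}
Since $f$ is $2$-Lipschitz for $d_\rho$, both $\rho$ and $\rho\circ f$ are constant on $2B_x$ up to a factor $1+O(1/S)$. So $Df\in\lambda\cM(\delta+C/S,\zeta)$ almost everywhere on $2B_x$. By convexity, $D\Pi_x$ lies in the same set. Also $f$ is $C\lambda$-Lipschitz on $2B_x$, so $|\Pi_x(x)-f(x)|\leq CS/\rho(f(x))$.

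Suppose that $x\in3Q$ and put $z=c_Q$. Then $|z-x|\leq C/\rho(x)$, so the radii of $B_x$ and $B_z$ differ by at most $C/(S\rho(x))$. Their symmetric difference has measure at most $C|B_x|/S$, and therefore $\|D\Pi_z-D\Pi_x\|\leq C\lambda/S$.

Let $F(y)$ be the mean of $f$ over $B(y;S/\rho(x))$. Then $F(x)=\Pi_x(x)$, and the same argument gives $\|DF-D\Pi_x\|\leq C\lambda/S$ on $[x,z]$. The comparison of radii gives $|F(z)-\Pi_z(z)|\leq C\lambda/(S\rho(x))$. Hence $|\Pi_z(z)-\Pi_x(z)|\leq C\lambda/(S\rho(x))$. After adding the rounding errors we obtain
\begin{equation}\label{E:AQ}
|A_Q(x)-\Pi_x(x)|\leq\frac{C\lambda}{S\rho(x)},\qquad\|DA_Q-D\Pi_x\|\leq\frac{C\lambda}S.
\end{equation}
Since $\sum\nabla\varphi_Q=0$, we have
\[D\tilde f(x)=\sum_Q\varphi_Q(x)DA_Q+\sum_Q(A_Q(x)-\Pi_x(x))\otimes\nabla\varphi_Q(x).\]
Thus \eqref{E:AQ} implies \eqref{E:round}, and with it the bound on $|\tilde f(x)-f(x)|$. That bound gives $\rho(\tilde f(x))=(1+O(1/S))\rho(f(x))$, and the first assertion follows.
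\end{proof}

A \emph{local form} of $\tilde f$ is a map $\tau=h_{Q'}^{-1}\circ\tilde f\circ h_Q:Q_0\to\R^n$, where $Q,Q'\in\cQ$ and $\tilde f(Q)$ meets $Q'$.

\begin{lemma}\label{L:finite}
For fixed $S$, only finitely many local forms occur as $\rho$, $f$, $Q$ and $Q'$ vary. Each is $C$-bi-Lipschitz.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:round}, $\ell_{Q'}\simeq1/\rho(\tilde f(x))\simeq1/\rho(f(x))$ for $x\in Q$, which gives the second assertion. For the first, write
\[\tau=\sum_P(\varphi_P\circ h_Q)\,(h_{Q'}^{-1}\circ A_P\circ h_Q),\]
where $P$ runs over the cubes of $\cQ$ such that $3P$ meets $Q$. The ratios $\ell_P/\ell_Q$ and $m_P/\ell_{Q'}$ are powers of $2$ between $1/C$ and $C$. So there are finitely many possibilities for the family of cubes $h_Q^{-1}(P)$, and this family determines the functions $\varphi_P\circ h_Q$ on $Q_0$.

For the same reason, the coefficients of $h_{Q'}^{-1}\circ A_P\circ h_Q$ are multiples of $1/(2^cS)$, where $c$ depends only on $n$. These coefficients are bounded by $C$, because of \eqref{E:round}, \eqref{E:AQ}, and the fact that $\tilde f(Q)$ meets $Q'$.
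\end{proof}

Now fix $\eps$ and a number $\zeta_0\in(0,1/8]$. Choose $S$ so that all errors $C/S$ in this section are at most $\eps^4$. Let $\cT$ be the finite set of all local forms of roundings of $(1/8,\zeta_0)$-maps, for all $S^2$-slow densities. Put $m=\lceil1/\eps\rceil$.

Given a nonempty closed $\Z^n$-periodic set $E$, define compact subsets of $Q_0$ by
\begin{equation}\label{E:Ei}
E_0=E\cap Q_0,\qquad E_{i+1}=E_i\cup\bigcup_{\tau\in\cT}\big((\tau(E_i)\cap Q_0)\cup\tau^{-1}(E_i)\big).
\end{equation}
Given also $\rho$, a number $\kappa>0$ and a sign, put $\cE_i=\bigcup_{Q\in\cQ}h_Q(E_i)$ and
\begin{equation}\label{E:u}
u(x)=\pm a\max_{0\leq i\leq m}\Big(1-\frac im\Big)\Big(1-\frac{d_\rho(x,\cE_i)}{2^i\kappa}\Big)_+,\qquad\rho'=e^u\rho.
\end{equation}
Note that $u$ does not depend on any particular map $f$.

\begin{lemma}\label{L:step}
There is $\eta>0$, depending only on $n,\eps,\zeta_0$, with the following property. Suppose that $|E\cap Q_0|\leq\eta$, that $\kappa$ is sufficiently small, and that $T$ is then sufficiently large. For every $T$-slow density $\rho$ the following hold.
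\begin{itemize}
\item[$(a)$] The density $\rho'$ is $(1/T)$-slow.
\item[$(b)$] $|B\cap\supp u|\leq\eps^{n+2}|B|$ for each ball $B$ of radius at least $\sup_B1/\rho$.
\item[$(c)$] For each $x$ there is $\ell$ with $\sqrt2\leq\ell\rho(x)<2\sqrt2$ such that $u=\pm a$ on $\ell E\cap B(x;T/(10\rho(x)))$.
\item[$(d)$] Fix $x_0,y_0$, and let $\delta\leq1/8$ and $\zeta\leq\zeta_0$. If there is a $(\delta,\zeta)$-map for $\rho$ pinned at scale $T$, then there is a $(\max\{\delta,2a\}+\eps,\ \zeta+\eps^4)$-map for $\rho'$ pinned at scale $1/T$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\nabla u|\leq a\rho/\kappa$, so $|\nabla(1/\rho')|\leq e^a(1/T+a/\kappa)\leq T$. This is $(a)$.

Let $U$ be the closed $C2^m\kappa$-neighborhood of $E_m$. For small $\kappa$ we have $U\subset3Q_0$ and
\begin{equation}\label{E:support}
\supp u\subset\bigcup_{Q\in\cQ}h_Q(U).
\end{equation}
If $B$ is as in $(b)$ and $3Q$ meets $B$, then $Q\subset CB$. Hence $|B\cap\supp u|\leq C|U||B|$. Now $|E_m|\leq(1+C\#\cT)^m\eta$, and $|U|\to|E_m|$ as $\kappa\to0$. This proves $(b)$.

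In $(c)$ take $\ell$ to be a power of $2$. Every dyadic cube of side $\ell$ that meets the stated ball belongs to $\cQ$, and $u=\pm a$ on $\cE_0$.

For $(d)$, let $f$ be the given map. By \eqref{E:Ei}, both $\tilde f$ and $\tilde f^{-1}$ send $\cE_i$ into $\cE_{i+1}$. Both are $2$-Lipschitz for $d_\rho$, so
\[d_\rho(\tilde f^{\pm1}(x),\cE_{i+1})\leq2d_\rho(x,\cE_i).\]
For $i<m$, term $i+1$ of the maximum in \eqref{E:u} at $\tilde f^{\pm1}(x)$ is therefore at least term $i$ at $x$ minus $1/m$. Term $m$ vanishes. It follows that
\[|u\circ\tilde f-u|\leq a/m\leq\eps/2.\]
So $\tilde f$ is a $(\delta+\eps,\zeta+\eps^4)$-map for $\rho'$.

It remains to restore the pinning. Put $\lambda=\rho(x_0)/\rho(y_0)$, $t=S/\rho(x_0)$, and
\[\psi(s)=(u(x_0)-u(y_0))\min\{1,\ S^{-1}\log^+(t/s)\}.\]
Let $\chi$ be the function equal to $1$ on $B(x_0;t)$, equal to $0$ outside $B(x_0;2t)$, and radially affine in between. Define
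\[f'(x)=\chi(x)\big(y_0+\lambda e^{\psi(|x-x_0|)}(x-x_0)\big)+(1-\chi(x))\tilde f(x).\]
If $T\geq2e^S$, then $f'$ is pinned at scale $1/T$ for $\rho'$. Outside $B(x_0;2t)$ it equals $\tilde f$.

Let $x\in B(x_0;2t)$. Since $f$ is pinned at scale $T$, we have $\Pi_x(y)=y_0+\lambda(y-x_0)$. By \eqref{E:round} and the bound $|s\psi'(s)|\leq1/S$,
\[Df'(x)=\lambda e^{\psi(|x-x_0|)}(\Id+O(1/S)).\]
Moreover $|f'(x)-y_0|\leq CS/\rho(y_0)$, so
\[\frac{\rho'(f'(x))}{\rho'(x)}=\lambda^{-1}e^{u(f'(x))-u(x)}(1+O(1/S)).\]
As $u$ has constant sign, both $|\psi|$ and $|u\circ f'-u|$ are at most $a$. The product of the last two displays thus lies in $\cM(2a+\eps,\eps^4)$, as required.
\end{proof}

\section{Carpets}\label{S:carpets}

Our first choice of $E$ is a finite stage of a Sierpi\'nski carpet. As in \cite{Bishop}, holes of relative size $\beta$ remove a proportion $\beta^n$ of the volume, while going around them costs only about $\beta^{n+1}$ in length. For a map $g$ into $\R^n$ and a segment $I=[p,q]$, write $\str(I)=|g(p)-g(q)|/|I|$. When a segment is subdivided, some piece has at least the same stretch.

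\begin{lemma}\label{L:detour}
Let $Z\subset\R^n$ be $s$-separated, let $0<\alpha\leq1/20$, and let $I$ be a segment with $|I|\geq s$. Suppose $g$ is $K$-Lipschitz on the $3s$-neighborhood of $I$. Then this neighborhood contains a segment $J$ with $|J|\geq s/4$, $\dist(J,Z)\geq\alpha s$, and
\[\str(J)\geq\str(I)-CK(\alpha^{n+1}+s/|I|).\]
\end{lemma}

\begin{proof}
We may assume that $s=1$. Translate the line through $I$ by a uniformly random perpendicular vector of length at most $1$. At most $C|I|$ points of $Z$ lie within distance $4$ of $I$. Each is within $\alpha$ of the translated line with probability at most $\alpha^{n-1}$. Fix a translate for which this happens for at most $C\alpha^{n-1}|I|$ of them.

For every $z\in Z$ within $\alpha$ of this line, let $z^*$ be its projection to the line. Replace the interval of length $1/2$ centered at $z^*$ by the other two sides of an isosceles triangle of height $4\alpha$. These sides stay at distance at least $2\alpha$ from $z^*$ and lie in $B(z;1/2)$. They add at most $64\alpha^2$ to the length. Distinct points $z^*$ are at least $3/4$ apart. We obtain a polygonal line at distance at least $\alpha$ from $Z$, whose edges we may subdivide to have lengths in $[1/4,1/2]$.

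Choose vertices whose projections to the line through $I$ are nearest to the endpoints of $I$. They are within $2$ of those endpoints. The path between them lies within $3$ of $I$ and has length at most $(1+C\alpha^{n+1})|I|+1$. By the triangle inequality, an edge of this path with the largest stretch has the required properties.
\end{proof}

\begin{lemma}\label{L:carpet}
Let $K\geq1$ and $0<\eta<1/2$. There are $\nu>0$ and a closed $\Z^n$-periodic set $E$ with $|E\cap Q_0|\leq\eta$ such that the following holds. Let $|I|\geq1$, and let $g$ map the $1$-neighborhood of $I$ into $\R^n$ with
\[K^{-1}|z-z'|-\nu\leq|g(z)-g(z')|\leq K|z-z'|.\]
Then this neighborhood contains a segment $J=[p',q']$ such that $|J|\geq\nu$, $\str(J)\geq(1-\eta)\str(I)$, and $B(g(p');|g(p')-g(q')|)\subset E$.
\end{lemma}

\begin{proof}
Let $1/\beta$ be a large integer, and put $N=\lceil\beta^{-n}\log(1/\eta)\rceil$ and $\alpha=10nK^2\beta$. Let $b$ be a large multiple of $1/\beta$, and put $s_i=b^{-i}$. Define
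\[H_i=s_i\Z^n+(0,\beta s_i)^n,\qquad E=\R^n\setminus(H_1\cup\dots\cup H_N),\qquad\nu=\frac{\beta s_N}{16K}.\]
Up to null sets, the $H_i$ depend on different digits in base $b$. So $|E\cap Q_0|=(1-\beta^n)^N\leq\eta$.

Starting from $J_0=I$, we choose segments $J_i$ with $|J_i|\geq s_i/(8K)$. At stage $i$, pick one point from each nonempty set $g^{-1}(B(\xi;2n\beta s_i))$, $\xi\in s_i\Z^n$. These points form an $s$-separated set $Z$, where $s=s_i/(2K)$. If $\dist(g(z),H_i)<\beta s_i$, then $z$ lies in one of these sets, and so
\[\dist(z,Z)\leq K(4n\beta s_i+\nu)<\alpha s.\]
Lemma~\ref{L:detour} now gives $J_i$ within $3s$ of $J_{i-1}$ such that
\[\dist(g(J_i),H_i)\geq\beta s_i,\qquad\str(J_i)\geq\str(J_{i-1})-CK(\alpha^{n+1}+1/b).\]
For large $b$, all the neighborhoods used here lie in the domain of $g$.

Since $N\alpha^{n+1}\to0$ as $\beta\to0$, we can choose $\beta$ and then $b$ so that the total loss of stretch is at most $\eta/(2K)\leq\eta\str(I)$. The segment $J_N$ lies within $2s_{i+1}/K$ of $J_i$. Hence $\dist(g(J_N),H_i)\geq\beta s_i/2$ for every $i$. Finally, subdivide $J_N$ into pieces with lengths in $[\nu,2\nu]$, and let $J$ be a piece of largest stretch. Then $|g(p')-g(q')|\leq\beta s_N/8$, so the stated ball misses every $H_i$.
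\end{proof}

Given $\eps$, take $\zeta_0=1/8$ and take $\eta\leq\eps/2$ as in Lemma~\ref{L:step}. Let $E$ be given by Lemma~\ref{L:carpet} with $K=4/\eps$, and use the positive sign in \eqref{E:u}. We call the passage from $\rho$ to $\rho'$ a \emph{carpet step}.

\begin{lemma}\label{L:carpetstep}
If $T$ is sufficiently large, then a carpet step applied to a $T$-slow density $\rho$ satisfies
\begin{equation}\label{E:close}
d_{\rho'}\leq(1+\eps)d_\rho+\eps,\qquad d_\rho\leq(1+\eps)d_{\rho'}+\eps.
\end{equation}
Moreover, let $I=[p,q]$ with $|I|\geq1$, and let $g$ map the $1$-neighborhood of $I$ into $\R^n$ with
\[\eps|z-z'|-1/T\leq d_\rho(g(z),g(z'))\leq|z-z'|/\eps.\]
Then this neighborhood contains a segment $[p',q']$ of length at least $1/T$ with
\[\frac{d_{\rho'}(g(p'),g(q'))}{|p'-q'|}\geq e^{a/2}\,\frac{d_\rho(g(p),g(q))}{|p-q|}.\]
\end{lemma}

\begin{proof}
Clearly $d_\rho\leq d_{\rho'}$. Suppose that $d_\rho(x,y)\leq1$, and translate $[x,y]$ by a uniformly random vector in $B(0;\eps/(10\rho(x)))$. Apply Lemma~\ref{L:step}$(b)$ to $B(x;3/\rho(x))$. It shows that the expected proportion of the translate lying in $\supp u$ is at most $C\eps^2$. Joining a suitable translate to $x$ and $y$ gives
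\[d_{\rho'}(x,y)\leq d_\rho(x,y)+C/T+C\eps^2+\eps/2\leq d_\rho(x,y)+\eps.\]
Cutting a longer geodesic into pieces of length at most $1$ proves \eqref{E:close}.

For the second assertion we may subdivide $I$ and assume that $|I|\leq2$. The image of $g$ then lies within $d_\rho$-distance $4/\eps$ of $x=g(p)$. Let $\ell$ be as in Lemma~\ref{L:step}$(c)$. By \eqref{E:slow}, the map $g/\ell$ satisfies the assumptions of Lemma~\ref{L:carpet} when $T$ is large. Let $[p',q']$ be the resulting segment. Then $u=a$ on $B(g(p');|g(p')-g(q')|)$, and every path from $g(p')$ to $g(q')$ joins the center of this ball to its boundary. So the desired inequality holds with the factor $e^a(1-\eta)(1-C/(\eps T))$, which is at least $e^{a/2}$.
\end{proof}

\section{Diamonds}\label{S:diamonds}

Our second choice of $E$ is a family of chains of rhombi. We lower the density on their sides just enough to make both routes around a rhombus as short as its diagonal. We must then check that the enlargement \eqref{E:Ei} creates no significant shortcuts. For this reason we take $\zeta_0=\eps^4$ in this section.

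Let $v=z/|z|$ with $z\in\Z^n\setminus\{0\}$, and let $w$ be a unit vector perpendicular to $v$. Define $\theta\in(0,\pi/2)$ by $\cos\theta=e^{-a}$, and put $v_\pm=v\cos\theta\pm w\sin\theta$. Let $s\leq\eps$ be such that $|z|/s$ is a positive integer. Let $\Gamma$ be the union of the sides of the rhombi with vertices
\[jsv,\qquad(j+1)sv,\qquad(j+\tfrac12)sv\pm\tfrac12s\tan\theta\,w\qquad(j\in\Z).\]
Take $E=\Gamma+m^{-1}\Z^n$, which is closed, periodic and of measure zero. Use the negative sign in \eqref{E:u}. We call the passage from $\rho$ to $\rho'$ a \emph{diamond step in direction $v$}.

\begin{lemma}\label{L:noshortcut}
If $s$, $\kappa$ and $1/T$ are chosen sufficiently small, in this order, then a diamond step applied to a $T$-slow density satisfies \eqref{E:close}.
\end{lemma}

\begin{proof}
Clearly $d_{\rho'}\leq d_\rho$. As before, it suffices to prove $d_\rho(x,y)\leq d_{\rho'}(x,y)+\eps$ when $d_{\rho'}(x,y)\leq1$.

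Call a compact set a \emph{$(v,\alpha,\sigma)$-thread} if any two of its points at distance greater than $\sigma$ span a line making an angle at most $\alpha$ with $\R v$. The set $E_0$ is a union of $(v,\eps^3,Cs/\eps^3)$-threads, one for each translate of $\Gamma$ that meets $Q_0$. Their number is bounded independently of $s$. It is also a finite union of $(v_\pm,0,0)$-threads.

Each $\tau\in\cT$ is $C$-bi-Lipschitz. It turns directions by at most $4\eps^4$, since it comes from a $(1/4,2\eps^4)$-map. So the $m$ stages of \eqref{E:Ei} increase the angle of a thread by at most $8\eps^3$ and multiply $\sigma$ by at most $C^m$. Passing to a $C2^m\kappa$-neighborhood adds at most $\eps^3$ to the angle, if we add $C2^m\kappa/\eps^3$ to $\sigma$.

Dilate coordinates so that $\rho(x)=1$. By \eqref{E:support}, the set $\supp u\cap B(x;2)$ then has two covers:
\begin{itemize}
\item by at most $N_1$ sets that are $(v,\eps^2,\sigma_1)$-threads, where $N_1$ is independent of $s$ and $\kappa$, and $\sigma_1\to0$ as $s,\kappa\to0$;
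\item by at most $N_2$ sets that are $(v_\pm,\eps^2,\sigma_2)$-threads, where $N_2$ is independent of $\kappa$, and $\sigma_2\to0$ as $\kappa\to0$.
\end{itemize}
These four numbers do not depend on $\rho$ or $x$.

Given $N$ closed sets, any path can be cut into at most $N$ arcs having both endpoints in one of the sets, together with arcs whose interiors miss all the sets. To do so, follow the path until it meets one of the sets, continue to its last visit to that set, and repeat with the remaining sets.

Let $\gamma$ be a $d_{\rho'}$-geodesic from $x$ to $y$. It lies in $B(x;2)$, where $\rho=1+O(\eps^2)$ for large $T$. Cut a subpath $\gamma'$ with endpoints $p,q$ using the second cover. Consider an arc with endpoints $p',q'$ in one thread. Either $|p'-q'|\leq\sigma_2$, or
\[|\langle p'-q',v\rangle|\leq(\cos\theta+\eps^2)|p'-q'|.\]
Since $e^u\geq\cos\theta$, the right side is at most $1+C\eps^2$ times the $\rho'$-length of the arc. On the other arcs $u=0$. Therefore
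\begin{equation}\label{E:calibrate}
|\langle p-q,v\rangle|\leq(1+C\eps^2)\len_{\rho'}(\gamma')+N_2\sigma_2.
\end{equation}

Now cut $\gamma$ using the first cover. If an arc has endpoints $p,q$ in one thread, then either $|p-q|\leq\sigma_1$ or $|p-q|\leq(1+\eps^2)|\langle p-q,v\rangle|$. Again $u=0$ on the other arcs. With \eqref{E:calibrate} this gives
\[|x-y|\leq(1+C\eps^2)\len_{\rho'}(\gamma)+N_1\sigma_1+2N_1N_2\sigma_2.\]
Choose $s$ and then $\kappa$ so that the last two terms are at most $\eps^2$. We obtain $d_\rho(x,y)\leq d_{\rho'}(x,y)+C\eps^2$, which suffices.
\end{proof}

For a map $F$ into a Hilbert space and a segment $I=[p,q]$, write $\str_\rho(I)=\|F(p)-F(q)\|/\len_\rho(I)$.

\begin{lemma}\label{L:diamondstep}
If $T$ is sufficiently large, then a diamond step in direction $v$, applied to a $T$-slow density $\rho$, has the following property. Let $I$ be a segment with $\len_\rho(I)\geq1$ that makes an angle at most $\alpha\leq a$ with $v$. Let $1\leq K\leq1/\eps$, and let $F$ map the $1$-neighborhood of $I$ for $d_\rho$ into a Hilbert space with
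\[K^{-1}d_\rho(x,y)-1/T\leq\|F(x)-F(y)\|\leq Kd_\rho(x,y)+1/T.\]
Then this neighborhood contains a segment $J$ with $\len_{\rho'}(J)\geq1/T$ and
\[\str_{\rho'}(J)^2\geq\str_\rho(I)^2+a/K^2-CK^2(\alpha+\eps).\]
\end{lemma}

\begin{proof}
We may subdivide $I=[p,q]$ and assume that $\len_\rho(I)\leq2$. Dilate coordinates so that $\rho(p)=1$. Near $I$ we have $\rho=1+O(1/T)$, and $u=-a$ on $\ell E$ for some $\ell\in[1,4]$.

Some chain in $\ell E$ has two vertices on its axis within $C(\alpha+\eps)$ of $p$ and $q$, respectively. Between them there is thus a rhombus $x_0x_1x_2x_3$, with $x_0$ and $x_2$ on the axis, for which
\[\|F(x_0)-F(x_2)\|\geq\big(\str_\rho(I)-CK(\alpha+\eps)\big)\ell s.\]
Since $|x_1-x_3|=\ell s\tan\theta$ and $\tan^2\theta\geq2a$, for large $T$ we also have
\[\|F(x_1)-F(x_3)\|\geq\ell s\sqrt a/K.\]
For any quadrilateral in a Hilbert space, the sum of the squares of the diagonals is at most the sum of the squares of the four sides. Each side of our rhombus has $\rho'$-length $(1+O(1/T))\ell s/2$. Since $\str_\rho(I)\leq2K$, a side $J$ of largest stretch satisfies the conclusion.
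\end{proof}

\section{Construction of the Homogeneous Spaces}\label{S:towers}

A \emph{tower} is a finite sequence of steps with parameters $\eps_k$ and $T_k$, together with scales $r_k>0$, for $1\leq k\leq N$. Each $T_k$ is large enough for the preceding lemmas. We impose the following conditions.
\begin{itemize}
\item The $\eps_k$ are distinct numbers of the form $2^{-j}a^2$ with $j\geq1$.
\item $T_{k+1}r_{k+1}\leq r_k/T_k$.
\item Either all steps are carpet steps, or all are diamond steps and $\eps_k$ increases with $k$.
\end{itemize}
Put $\rho_0=1$ and $\rho_k=e^{u_k}\rho_{k-1}$, where $u_k$ is the function that the $k$th step assigns to $\rho_{k-1}/r_k$. This is legitimate: by Lemma~\ref{L:step}$(a)$, the density $\rho_k$ is $(r_k/T_k)$-slow, so $\rho_k/r_{k+1}$ is $T_{k+1}$-slow.

Write $d_k=d_{\rho_k}$. Iterating \eqref{E:close} shows that for $k\leq l$, with $e_{kl}=\eps_k+\dots+\eps_l\leq a^2$,
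\begin{equation}\label{E:compare}
d_l\leq(1+2e_{kl})d_{k-1}+r_k,\qquad d_{k-1}\leq(1+2e_{kl})d_l+r_k.
\end{equation}

\begin{lemma}\label{L:tower}
Every tower has the following properties.
\begin{itemize}
\item[$(a)$] $(\R^n,d_N)$ is $e^{3a}/(1-a)$-bi-Lipschitz homogeneous.
\item[$(b)$] The distance $d_N$ and the measure $\rho_N^n\,dx$ satisfy \eqref{E:DS}. Also, $\rho_N$ takes the value $1$.
\item[$(c)$] For carpet steps, $\rho_N^n$ is an $A_1$ weight with constant $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $x_0,y_0$, the translation taking $x_0$ to $y_0$ is a $(0,0)$-map for $\rho_0$, pinned at every scale. We apply Lemma~\ref{L:step}$(d)$ repeatedly. A map pinned at scale $1/T_k$ for $\rho_k/r_k$ is pinned at scale $T_{k+1}$ for $\rho_k/r_{k+1}$. Before step $k$ we have $\delta\leq2a+\sum_{i<k}\eps_i$ and $\zeta\leq\sum_{i<k}\eps_i^4$. For diamond steps the last sum is less than $\eps_k^4$. So the lemma applies at every step. We end with a $(3a,a)$-map for $\rho_N$ taking $x_0$ to $y_0$, which proves $(a)$.

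Now let $B=B(x;t)$ and $|x-y|=t$. Let $k$ be the first index with $t\rho_{k-1}(x)\geq4r_k$, or $k=N+1$ if there is none. Put $\lambda=\rho_{k-1}(x)$. We claim that
\[\lambda/2\leq\rho_{k-1}\leq2\lambda\quad\text{on }B.\]
This is clear if $k=1$. Otherwise $t\rho_{k-2}(x)<4r_{k-1}$, and the claim follows from \eqref{E:slow} and $|u_{k-1}|\leq a$. Consequently $\lambda t/2\leq d_{k-1}(x,y)\leq2\lambda t$. By \eqref{E:compare} and the choice of $k$, we get $d_N(x,y)\simeq\lambda t$.

For $i\geq k$ we have $t\rho_{i-1}\geq2e^{-a(i-k)}r_k\geq r_i$ on $B$. So Lemma~\ref{L:step}$(b)$ gives $|B\cap\supp u_i|\leq\eps_i|B|$. In particular $\rho_N=\rho_{k-1}$ on at least half of $B$. For large $t$ we have $k=1$, so $\rho_N$ takes the value $1$.

Consider the points of $B$ at which the smallest $\eps_i$ with $i\geq k$ and $u_i\neq0$ equals $2^{-j}a^2$. They form a set of measure at most $2^{-j}|B|$. At each of them at most $j$ of these functions $u_i$ are nonzero. Hence
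\[\tfrac12(\lambda/2)^n|B|\leq\int_B\rho_N^n\leq(2\lambda)^n\Big(1+\sum_{j\geq1}2^{-j}e^{naj}\Big)|B|\leq C\lambda^n|B|.\]
This proves $(b)$. For carpet steps $\rho_N\geq\rho_{k-1}\geq\lambda/2$ on $B$, and $(c)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:small}]
Take an infinite sequence of carpet steps with $\eps_k=2^{-k}a^2$, $r_1=1$ and $r_{k+1}=r_k/(T_kT_{k+1})$. The distances $d_k$ increase, and by \eqref{E:compare} they converge locally uniformly to a distance $d$. It is continuous and dominates the Euclidean distance, so it is proper and induces the usual topology. Midpoints for $d_k$ subconverge to midpoints for $d$, so $d$ is geodesic.

By Lemma~\ref{L:tower} and monotone convergence, $\omega=\lim\rho_k^n$ is an $A_1$ weight, and \eqref{E:DS} holds for $d$ and $\omega\,dx$. Fact~\ref{F:DS} gives $(a)$.

Given $x_0,y_0$, choose $L$-bi-Lipschitz homeomorphisms $f_k$ of $(\R^n,d_k)$ with $f_k(x_0)=y_0$. Since $|f_k^{\pm1}(x)-f_k^{\pm1}(y)|\leq Ld(x,y)$, the Arzel\`a--Ascoli Theorem applies to these maps and their inverses. A limit is an $L$-bi-Lipschitz homeomorphism of $X$ taking $x_0$ to $y_0$. This proves $(b)$.

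Suppose that $g$ is a $K$-bi-Lipschitz embedding of a Euclidean ball into $X$. By \eqref{E:compare} we have $d_{k-1}\leq d\leq2d_k+r_{k+1}\leq4d_{k-1}+r_k/T_k$. Thus, for all large $k$,
\[\eps_k|z-z'|-r_k/T_k\leq d_{k-1}(g(z),g(z'))\leq|z-z'|/\eps_k.\]
After rescaling by $r_k$, this is the assumption of Lemma~\ref{L:carpetstep}. Fix a large $k_0$, start with a segment of length $r_{k_0}$ at the center of the ball, and apply that lemma for $k=k_0,k_0+1,\dots$. Step $k$ yields a segment $[p_k,q_k]$ of length at least $r_k/T_k\geq r_{k+1}$, within $r_k$ of the preceding one. So the process continues indefinitely inside the ball. The positive ratios
\[\frac{d_k(g(p_k),g(q_k))}{|p_k-q_k|}\]
grow by a factor of at least $e^{a/2}$ at each step. But they are at most $K$, since $d_k\leq d$. This contradiction proves $(c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:large}]
Let $(v_j)_{j\geq1}$ be a sequence of rational directions in which each rational direction occurs infinitely often. Let $\mathsf D_j$ be a diamond step in direction $v_j$, with parameters $2^{-j}a^2$ and $\bar T_j$. Fix a large number $R$, and give $\mathsf D_j$ the scale $\bar r_j$, where $\bar r_1=R\bar T_1$ and $\bar r_{j+1}=\bar T_j\bar T_{j+1}\bar r_j$.

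For each $N$, the steps $\mathsf D_N,\mathsf D_{N-1},\dots,\mathsf D_1$ form a tower. Its final density $\rho^{(N)}$ is $R$-slow and at most $1$. By Lemma~\ref{L:tower}$(b)$ we may translate the tower so that $\rho^{(N)}(0)=1$. Then
\[1\leq1/\rho^{(N)}(x)\leq1+|x|/R.\]
Along a subsequence, $\rho^{(N)}$ converges locally uniformly to a positive $R$-slow function $\rho$. Write $d^{(N)}$ and $d$ for the corresponding distances. Each of them places $x$ at distance at least $R\log(1+|x|/R)$ from $0$. So they are proper, and their balls of a given radius about $0$ lie in one compact set. It follows that $d^{(N)}/d\to1$, uniformly on pairs of distinct points in any compact set.

Lemma~\ref{L:tower} now passes to the limit as before. Thus $(\R^n,d)$ satisfies $(a)$ and is $e^{3a}/(1-a)$-bi-Lipschitz homogeneous.

Suppose that a map $F$ into a Hilbert space satisfies
\[K^{-1}d(x,y)-K\leq\|F(x)-F(y)\|\leq Kd(x,y)+K\]
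for some $K\geq1$. Put $K'=8K$. Choose $\alpha\leq\min\{a,1/K'\}$ so small that the gain in Lemma~\ref{L:diamondstep}, for $K'$ and $\eps\leq\alpha$, is at least $a/(2K'^2)$. Choose $j_0\geq2$ so that $2^{-j}a^2\leq\alpha$ and $\bar r_j/\bar T_j\geq2K$ for $j\geq j_0$.

Given $G\geq1$, choose $G$ disjoint finite intervals of integers beyond $j_0$, in each of which the $v_j$ come within angle $\alpha$ of every direction. Let $j_1$ be the largest integer used. Fix $N>j_1$ so large that $d^{(N)}$ and $d$ agree up to a factor $2$ on the $d^{(N)}$-ball $\Omega$ of radius $10\bar r_{j_1}$ about $0$. We work in this tower. If its $k$th step is $\mathsf D_j$ with $j\geq j_0$, then $d^{(N)}\leq d_{k-1}\leq2d_k\leq4d^{(N)}+2r_{k+1}$ by \eqref{E:compare}. Hence on $\Omega$
\[d_{k-1}(x,y)/K'-r_k/T_k\leq\|F(x)-F(y)\|\leq K'd_{k-1}(x,y)+r_k/T_k.\]
After rescaling by $r_k$, this is the assumption on $F$ in Lemma~\ref{L:diamondstep}.

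Start with a segment from $0$ whose length, for the density preceding $\mathsf D_{j_1}$, is $\bar r_{j_1}$. Go through the steps $\mathsf D_{j_1},\dots,\mathsf D_{j_0}$. If the direction of the current segment is within $\alpha$ of that of the step, apply Lemma~\ref{L:diamondstep}. Otherwise keep the segment; its stretch does not decrease, because the density does not increase. In both cases the segment after the $k$th step has $\rho_k$-length at least $r_k/T_k\geq r_{k+1}$. All the segments and neighborhoods involved remain in $\Omega$.

The lemma is applied at least once in each of the $G$ intervals. So the square of the final stretch is at least $Ga/(2K'^2)$. On the other hand, the final segment has length at least $2K$ for the current density, so its stretch is at most $2K+1$. This is a contradiction for large $G$.

Finally we smooth $\rho$. The partition of unity of Section~\ref{S:invariant} uses only \eqref{E:slow}, so we may define $\log\rho^*=\sum_Q\varphi_Q\log\rho(c_Q)$. Then $|\log(\rho^*/\rho)|\leq C/R$, and the derivatives of $\log\rho^*$ of order $i\geq1$ are bounded by $C(n,i)\rho^i/R$. Thus, in the charts $y\mapsto x+y/\rho(x)$ on the unit ball, the smooth metric $\rho^*|dx|$ is uniformly comparable to the Euclidean metric and has uniformly bounded derivatives of each order. It therefore has bounded curvature and positive injectivity radius. Its distance is $e^{C/R}$-bi-Lipschitz equivalent to $d$, so for large $R$ it has all the required properties.
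\end{proof}

\section{Proofs of the Remaining Results}\label{S:remains}

\begin{proof}[Proof of Corollary~\ref{C:sharp}]
If $L=1$, then the isometry group acts transitively and Fact~\ref{F:Freeman} applies. If $L>1$, then Theorem~\ref{T:small} with $n=2$ is a counterexample to $(a)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:QC}]
Take $\omega$ and $d$ from Theorem~\ref{T:small}. Suppose that $f$ is quasiconformal and $Jf$ is comparable to $\omega$. Since $f$ is quasisymmetric, $|f(x)-f(y)|^n$ is comparable to $|f(B(x;|x-y|))|$, and hence to $d(x,y)^n$. Then $f^{-1}$ contradicts Theorem~\ref{T:small}$(c)$.
\end{proof}

The homogeneous spaces in Corollary~\ref{C:graph} need not be locally compact. To handle them we use Hrushovski's quasi-model theorem \cite{Hrushovski}, in the form stated in \cite[Theorem 2.9]{Machado}. A symmetric subset $\Lambda\ni1$ of a group is an \emph{approximate subgroup} if finitely many left translates of $\Lambda$ cover $\Lambda^2$. Two sets are \emph{commensurable} if each is covered by finitely many left translates of the other.

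\begin{fact}\label{F:Hrushovski}
Let $\Lambda$ be an approximate subgroup that generates a group $G$. There are a subgroup $G_0$ of finite index, a locally compact group $H$, a compact conjugation invariant set $D\subset H$, and a map $\phi:G_0\to H$ with the following properties.
\begin{itemize}
\item $\phi(gh)\in D\phi(g)\phi(h)$ for all $g,h\in G_0$.
\item $\phi^{-1}(WD)$ is commensurable with $\Lambda$ for every relatively compact neighborhood $W$ of the identity.
\item $\phi(G_0)$ is relatively dense in $H$.
\end{itemize}
\end{fact}

The second fact rests on work of Guivarc'h and Losert; see \cite{Breuillard}.

\begin{fact}\label{F:growth}
A compactly generated locally compact group of polynomial growth is quasi-isometric to a simply connected nilpotent Lie group. If the growth is quadratic, this Lie group is $\R^2$.
\end{fact}

\begin{proof}[Proof of Corollary~\ref{C:graph}]
Let $X$ be the plane given by Theorem~\ref{T:large}. Take a maximal $1$-separated subset of $X$, and join points at distance at most $3$. The resulting graph is connected and quasi-isometric to $X$. It has bounded degree and quadratic growth by Ahlfors regularity, and it is roughly transitive by homogeneity.

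Suppose that $X$ is quasi-isometric to a space $Y$ whose isometry group $G$ is transitive. Fix $y_0\in Y$ and give $G$ the left invariant pseudodistance $d_Y(gy_0,hy_0)$. Then $G$ is quasi-isometric to the proper geodesic space $X$. So a sufficiently large ball $\Lambda$ about the identity generates $G$, and every bounded set is covered by finitely many left translates of $\Lambda$. In particular, $\Lambda$ is an approximate subgroup.

Apply Fact~\ref{F:Hrushovski}. Since $G_0$ has finite index, it too is quasi-isometric to $X$. The first two properties show that a subset of $G_0$ is bounded exactly when its image is relatively compact. They also give $\phi(g)^{-1}\phi(h)\in D\phi(g^{-1}h)$. Together with the third property, this says that $\phi$ is a coarse equivalence. As $X$ is geodesic, it follows that $H$ is compactly generated and quasi-isometric to $X$, and so has quadratic growth (see \cite[Chapters 3 and 4]{CH}). By Fact~\ref{F:growth}, $X$ is quasi-isometric to $\R^2$. This contradicts Theorem~\ref{T:large}.
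\end{proof}

\begin{thebibliography}{LD11b}

\bibitem[Ben13]{Benjamini} I.~Benjamini, \emph{Coarse geometry and randomness}, Lecture Notes in Math., vol.~2100, Springer, 2013.

\bibitem[BFT17]{BFT} I.~Benjamini, H.~Finucane, and R.~Tessera, \emph{On the scaling limit of finite vertex transitive graphs with large diameter}, Combinatorica \textbf{37} (2017), 333--374.

\bibitem[Ber89]{Berestovskii} V.~N. Berestovski\u{\i}, \emph{Homogeneous manifolds with an intrinsic metric. II}, Sibirsk. Mat. Zh. \textbf{30} (1989), no.~2, 14--28.

\bibitem[Bis07]{Bishop} C.~J. Bishop, \emph{An $A_1$ weight not comparable with any quasiconformal Jacobian}, Contemp. Math. \textbf{432} (2007), 7--18.

\bibitem[BHS04]{BHS} M.~Bonk, J.~Heinonen, and E.~Saksman, \emph{The quasiconformal Jacobian problem}, Contemp. Math. \textbf{355} (2004), 77--96.

\bibitem[Bre14]{Breuillard} E.~Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. \textbf{8} (2014), 669--732.

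\bibitem[BK98]{BK} D.~Burago and B.~Kleiner, \emph{Separated nets in Euclidean space and Jacobians of bi-Lipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998), 273--282.

\bibitem[CH16]{CH} Y.~Cornulier and P.~de~la Harpe, \emph{Metric geometry of locally compact groups}, EMS Tracts in Math., vol.~25, 2016.

\bibitem[DS90]{DS} G.~David and S.~Semmes, \emph{Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings}, Analysis and partial differential equations, Dekker, 1990, pp.~101--111.

\bibitem[Fre13]{Freeman} D.~M. Freeman, \emph{Transitive bi-Lipschitz group actions and bi-Lipschitz parameterizations}, Indiana Univ. Math. J. \textbf{62} (2013), 311--331; arXiv:1203.4535.

\bibitem[FLD21]{FLD} D.~Freeman and E.~Le~Donne, \emph{Toward a quasi-M\"obius characterization of invertible homogeneous metric spaces}, Rev. Mat. Iberoam. \textbf{37} (2021); arXiv:1812.03313.

\bibitem[Hru20]{Hrushovski} E.~Hrushovski, \emph{Beyond the Lascar group}, arXiv:2011.12009.

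\bibitem[Laa02]{Laakso} T.~J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$}, Bull. London Math. Soc. \textbf{34} (2002), 667--676.

\bibitem[LP01]{LP} U.~Lang and C.~Plaut, \emph{Bilipschitz embeddings of metric spaces into space forms}, Geom. Dedicata \textbf{87} (2001), 285--307.

\bibitem[LD11a]{LD-doubling} E.~Le~Donne, \emph{Doubling property for biLipschitz homogeneous geodesic surfaces}, J. Geom. Anal. \textbf{21} (2011), 783--806.

\bibitem[LD11b]{LD-smooth} E.~Le~Donne, \emph{Geodesic manifolds with a transitive subset of smooth biLipschitz maps}, Groups Geom. Dyn. \textbf{5} (2011), 567--602.

\bibitem[Mac23]{Machado} S.~Machado, \emph{The structure of approximate lattices in linear groups}, arXiv:2306.09899.

\bibitem[Mit85]{Mitchell} J.~Mitchell, \emph{On Carnot--Carath\'eodory metrics}, J. Differential Geom. \textbf{21} (1985), 35--45.

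\bibitem[Sem93]{Semmes-strong} S.~Semmes, \emph{Bi-Lipschitz mappings and strong $A_\infty$ weights}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{18} (1993), 211--248.

\bibitem[Sem96]{Semmes-params} S.~Semmes, \emph{On the nonexistence of bi-Lipschitz parameterizations and geometric problems about $A_\infty$-weights}, Rev. Mat. Iberoamericana \textbf{12} (1996), 337--410.

\end{thebibliography}

\end{document}
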